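# On pressure-activated layers and large-data flows of incompressible fluids with pressure-dependent viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study incompressible fluids whose viscosity depends on the pressure alone and grows superlinearly with it, as in the Barus law. In the first part we regard them as fluids in which the pressure activates a rigid response, and we show that thin activated layers can produce every strictly dissipative mean response. In the second part we prove that the steady and the unsteady equations of motion have weak solutions in three-dimensional bounded domains for arbitrarily large data. The solutions adhere to the boundary, have a prescribed mean pressure and an integrable stress, and satisfy the energy equality. They are not unique, even when a classical solution exists.

## 1. Introduction

The pressure in an incompressible fluid is usually regarded as a mere reaction. It keeps the motion isochoric and has no influence on the resistance to shear. Stokes [20] already understood the latter to be an approximation. In a lubricated contact the density of an oil changes moderately, whereas its viscosity changes by many orders of magnitude. Such a fluid is modelled as incompressible, with the Cauchy stress

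$$T=-pI+\mu(p)\,Dv. \tag{1.1}$$

Here $Dv$ is the symmetric part of the velocity gradient and $\mu$ is twice the shear viscosity. The standard choice is the law of Barus [1], $\mu(p)=\mu_0e^{\alpha p}$ with $\mu_0,\alpha>0$.

Whether the resulting equations can be solved for large data is an old question. Renardy [18] observed that they lose ellipticity when the largest eigenvalue of $\mu'(p)Dv$ reaches one, and he proved local well-posedness below this threshold. Gazzola [10] and Gazzola and Secchi [11] obtained solutions under smallness conditions. A large-data theory was initiated by Málek, Nečas and Rajagopal [14], and was extended to steady flows [8], to Navier's slip [3] and to unbounded viscosities [4]. That theory needs a viscosity which also depends on the shear rate, in such a way that $|\partial_p\mu|\,|Dv|$ stays below a fixed constant. It therefore excludes every nonconstant law of the form (1.1). To our knowledge, large-data existence for the Barus law has remained open for both steady and unsteady flows.

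We borrow the language of activated fluids from Blechta, Málek and Rajagopal [2]. They describe a fluid by a graph relating stress and rate of strain, with the rigid body as one extreme response, and they let the fluid change its response in the part of the flow where some quantity is large. Their analysis concerns monotone graphs activated by the shear rate. We let the pressure be the activating quantity. If $\mu(p)/p\to\infty$, then a stress of the size of the pressure produces almost no strain. The fluid can therefore become nearly rigid inside a thin layer, and the layer can carry the very stress that keeps it activated.

The first part of the paper (Section 2) determines what such layers do to the mean response. All that survives of (1.1) is an inequality for the stress power.

The second part (Section 3) turns this into an existence theory. For every continuous, strictly increasing and superlinear $\mu$, we construct steady flows for arbitrarily large forces (Theorem 3.4), and unsteady flows on any time interval for every initial velocity of finite energy (Theorem 3.5). We also show that every regular Navier–Stokes flow with viscosity above the infimum of that in (1.1) is a uniform limit of such flows, and that weak–strong uniqueness fails (Corollary 3.3).

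## 2. Piezoviscous fluids as activated fluids

Throughout the paper we assume that

$$\mu:\mathbb R\to(0,\infty)\ \text{ is continuous and strictly increasing},\qquad \lim_{p\to+\infty}\frac{\mu(p)}{p}=\infty. \tag{2.1}$$

Let $\mathbb M$ be the space of symmetric $3\times3$ matrices with the Frobenius norm, $\mathbb M_0$ its traceless subspace, and $\operatorname{dev}$ the orthogonal projection onto $\mathbb M_0$. We write $n\odot a=\frac12(n\otimes a+a\otimes n)$. A *state* is a pair $z=(D,T)\in\mathbb M_0\times\mathbb M$. Its pressure is $p=-\frac13\operatorname{tr}T$ and its deviatoric stress is $S=\operatorname{dev}T$.

### 2.1. The constitutive graph and the dissipative states

The relation (1.1) defines the closed graph

$$\mathcal G=\{(D,T);\ S=\mu(p)D\}.$$

We fix a lower bound $p_-\in[-\infty,\infty)$ for the pressure, put $\mu_-=\lim_{p\downarrow p_-}\mu(p)\ge0$, and introduce the open set

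$$\mathcal U=\{(D,T);\ p>p_-,\ \ T:D>\mu_-|D|^2\}.$$

Note that $D\ne0$ on $\mathcal U$, and that $\mathcal G\cap\mathcal U$ consists of the states in $\mathcal G$ with $D\neq0$ and $p>p_-$.

For $z=(D,T)\in\mathcal U$ we set

$$\lambda=\frac{T:D}{|D|^2},\qquad R=S-\lambda D,\qquad p^\flat=\min\{p,\mu^{-1}(\lambda)\},\qquad m=\lambda-\mu(p^\flat).$$

Then $R:D=0$, $m\ge0$ and $p^\flat>p_-$. The state $z^\flat=(D,T^\flat)$ with $T^\flat=-p^\flat I+\mu(p^\flat)D$ belongs to $\mathcal G\cap\mathcal U$, and

$$T=T^\flat+mD+R-(p-p^\flat)I. \tag{2.2}$$

We measure the violation of (1.1) by the *defect*

$$c(z)=|R|+(p-p^\flat)+m\,(|D|+|D|^2).$$

It is continuous on $\mathcal U$ and vanishes on $\mathcal G\cap\mathcal U$. By (2.2),

$$|T-T^\flat|+|T:D-T^\flat:D|\le2c(z). \tag{2.3}$$

Since $|R|$, $|p|$ and $\lambda|D|$ are at most $|T|$, and $m\le\lambda$, we also have

$$c(z)\le3|T|+T:D+|\mu^{-1}(\lambda_0)|\qquad\text{if }\lambda\ge\lambda_0>\mu_-. \tag{2.4}$$

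### 2.2. Layered states

Two constant states can meet along a plane with normal $n$ if the velocity and the traction are continuous across it. This means that their difference belongs to the cone

$$\mathcal C=\{(n\odot a,\tau);\ |n|=1,\ a\cdot n=0,\ \tau\in\mathbb M,\ \tau n=0\}.$$

Since $\tau:(n\odot a)=0$, the function $T:D-\mu_-|D|^2$ is concave along the directions of $\mathcal C$. Hence a segment with direction in $\mathcal C$ lies in $\mathcal U$ if its end points do. A function on $\mathcal U$ is called *$\mathcal C$-convex* if it is convex on all such segments.

For a unit vector $n$ we put

$$P_nD=D-2\,n\odot\big(Dn-(n\cdot Dn)n\big).$$

This is the orthogonal projection in $\mathbb M_0$ whose kernel consists of the shears $n\odot a$ with $a\cdot n=0$. It satisfies $(P_nD)n=(n\cdot Dn)n$.

A *null frame* of $D$ is an orthonormal basis in which $D$ has zero diagonal. Such frames exist by Lemma A.1. In a null frame $(e_1,e_2,e_3)$, the matrix $P_{e_3}D$ retains only the entries $D_{12}=D_{21}$, and similarly for $e_1$ and $e_2$. Consequently

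$$D=\sum_iP_{e_i}D,\qquad |D|^2=\sum_i|P_{e_i}D|^2. \tag{2.5}$$

### 2.3. Stresses carried by activated layers

The next statement says that each excess term in (2.2) can be carried by layers of vanishing volume. Reinforcement by thin stiff layers is familiar from the theory of composites, see Milton and Cherkaev [15]. Here the stiffness has to be generated by the stress itself.

**Proposition 2.1.** *Let $h:\mathcal U\to\mathbb R$ be continuous and $\mathcal C$-convex. Assume that, for some continuous $\omega:\mathbb M_0\to\mathbb R$,*

$$h(D,T)\le|T|+T:D+\omega(D)\qquad\text{on }\mathcal G\cap\mathcal U. \tag{2.6}$$

*Then $h(z)\le h(z^\flat)+27\,c(z)$ for all $z\in\mathcal U$.*

*Proof.* Let $D\ne0$. We say that $\tau\in\mathbb M$ *can be added at $D$ for the price $K$* if $\operatorname{tr}\tau\le0$, $\tau:D\ge0$ and

$$h(D,T+\tau)\le h(D,T)+K\qquad\text{whenever }(D,T)\in\mathcal U.$$

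The two sign conditions guarantee that $(D,T+\tau)\in\mathcal U$. A sum of such matrices can be added for the sum of their prices.

**Step 1. A single layer.** Let $(D,T)\in\mathcal U$, $|n|=1$, $\operatorname{tr}\tau\le0$ and $\tau:D\ge0$. Suppose that there are states $z_j=(D_j,T_j)\in\mathcal G\cap\mathcal U$ and numbers $\theta_j\to0+$ with

$$T_jn=Tn,\qquad D_j\to P_nD,\qquad \theta_jT_j\to\tau. \tag{2.7}$$

We claim that

$$h(D,T+\tau)\le h(D,T)+|\tau|+\tau:D. \tag{2.8}$$

The states $z_j'=(D+P_n(D_j-D),T)$ converge to $(D,T)$, so they lie in $\mathcal U$ for large $j$. Moreover $z_j-z_j'\in\mathcal C$. Hence

$$h\big((1-\theta_j)z_j'+\theta_jz_j\big)\le(1-\theta_j)h(z_j')+\theta_jh(z_j).$$

The argument on the left converges to $(D,T+\tau)\in\mathcal U$. By (2.6) and (2.7), the upper limit of $\theta_jh(z_j)$ is at most $|\tau|+\tau:P_nD$. Since $\tau n=0$, we have $\tau:P_nD=\tau:D$. The continuity of $h$ now gives (2.8).

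**Step 2. Layers that deform in their own plane.** *If $n\cdot Dn=0$ and $m\ge0$, then $mP_nD$ can be added at $D$ for the price $m(|P_nD|+|P_nD|^2)$.*

We may assume that $mP_nD\ne0$. Given $(D,T)\in\mathcal U$ with pressure $p$, put

$$T_j=T+\mu(j)P_nD-\tfrac32(j-p)(I-n\otimes n),\qquad D_j=\frac{\operatorname{dev}T_j}{\mu(j)},\qquad\theta_j=\frac m{\mu(j)}.$$

The pressure of $T_j$ is $j$, so $(D_j,T_j)\in\mathcal G$. Also $T_jn=Tn$, because $(P_nD)n=0$. By (2.1), $D_j\to P_nD$ and $\theta_jT_j\to mP_nD$. For large $j$ we have $D_j\ne0$ and $j>p_-$, so Step 1 applies.

**Step 3. Rigid layers.** *If $P_nD=0$, $\tau n=0$ and $\operatorname{tr}\tau\le0$, then $\tau$ can be added at $D$ for the price $|\tau|$.*

Here $\tau:D=0$. Assume first that $\operatorname{tr}\tau<0$, and put

$$T_j=T+j\tau,\qquad p_j=-\tfrac13\operatorname{tr}T_j,\qquad D_j=\frac{\operatorname{dev}T_j}{\mu(p_j)},\qquad\theta_j=\frac1j.$$

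The pressure $p_j$ grows linearly in $j$, so (2.1) gives $D_j\to0=P_nD$. Since $\tau n=0$ and $\tau\ne0$, we have $\operatorname{dev}\tau\neq0$, and thus $D_j\ne0$ for large $j$. Step 1 applies again.

If $\operatorname{tr}\tau=0$, we use this result for $\tau-\delta(I-n\otimes n)$ and let $\delta\to0+$.

**Step 4. Layers within layers.** *If $\tau$ is diagonal in a null frame of $D$ and $\operatorname{tr}\tau\le0$, then $\tau$ can be added at $D$ for the price $9|\tau|$.*

We work in this frame. Consider first $\tau=\operatorname{diag}(\alpha_1,\alpha_2,0)$ with $\alpha_1+\alpha_2\le0$. We show that the price is at most $3|\tau|$.

Put $E=P_{e_3}D$. If $E=0$, the claim follows from Step 3. Otherwise $E$ is a nonzero multiple of $e_1\odot e_2$, so $P_{e_1}E=P_{e_2}E=0$. Write

$$\tau=\operatorname{diag}(\alpha_1,0,-\alpha_1)+\operatorname{diag}(0,\alpha_2,\alpha_1).$$

Step 3, used with the normals $e_2$ and $e_1$, shows that $\tau/\theta$ can be added at $E$ for the price $3|\tau|/\theta$, for every $\theta\in(0,1)$.

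Given $(D,T)\in\mathcal U$, fix $\beta$ so large that $(E,T+\beta E)\in\mathcal U$. The state $z_\theta=(E,T+\beta E+\tau/\theta)\in\mathcal U$ differs from $(D,T)$ by an element of $\mathcal C$ with normal $e_3$. Therefore

$$h\big((1-\theta)(D,T)+\theta z_\theta\big)\le(1-\theta)h(D,T)+\theta\,h(E,T+\beta E)+3|\tau|.$$

Letting $\theta\to0$, we obtain $h(D,T+\tau)\le h(D,T)+3|\tau|$.

A general $\tau=\operatorname{diag}(\alpha_1,\alpha_2,\alpha_3)$ with $\operatorname{tr}\tau\le0$ is the sum of $\operatorname{diag}(\alpha_1,-\alpha_1,0)$ and $\operatorname{diag}(0,\alpha_1+\alpha_2,\alpha_3)$. After relabelling the frame, both are of the type just treated, and both have norm at most $\sqrt2|\tau|$. Since $6\sqrt2<9$, the claim follows.

**Step 5. Conclusion.** We start from $z^\flat$ and add the three terms in (2.2).

- By (2.5) and Step 2, the term $mD$ has the price $m(\sqrt3|D|+|D|^2)$.
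- By Step 4, the term $-(p-p^\flat)I$ has the price $9\sqrt3\,(p-p^\flat)$.
- By Lemma A.1, $R=\sum_i\operatorname{dev}(a_i\otimes a_i)$ with $\sum_i|a_i|^2=3|R|$, and each summand is diagonal in some null frame of $D$. By Step 4, $R$ has the price $27|R|$.

The total is at most $27c(z)$. ∎

### 2.4. Realization by oscillating fields

Let $Y=(0,1)^4$, with variables $(t,x)$. For steady flows we take $Y=(0,1)^3$ and omit $t$. The operators $\operatorname{div}$, $\nabla$ and $D$ act on $x$ only.

A *test pair* on an open set $G$ is a pair $\Phi,\sigma\in C_c^\infty(G;\mathbb M)$ with $\operatorname{div}\operatorname{div}\Phi=0$ and $\operatorname{div}\sigma=0$. It generates the solenoidal velocity $\varphi=\operatorname{div}\Phi$ and the field of states $w=(D\varphi,\sigma)$.

A test pair on $Y$ can be transplanted to any cube $(t_0,x_0)+\rho Y$. We extend it periodically in $x$ and, for $k\in\mathbb N$, define on that cube

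$$\Phi_k=\frac{\rho^2}{k^2}\,\Phi\Big(\frac{t-t_0}\rho,\frac{k(x-x_0)}\rho\Big),\qquad\sigma_k=\sigma\Big(\frac{t-t_0}\rho,\frac{k(x-x_0)}\rho\Big). \tag{2.9}$$

The field $w_k$ has the same range and the same normalized distribution as $w$, while $\varphi_k$ and $\partial_t\Phi_k$ tend to zero uniformly as $k\to\infty$.

For $q\in[2,\infty)$, $L\ge1$ and $z_0=(D_0,T_0)$, $z=(D,T)$ in $\mathcal U$, we put

$$g(z_0;z)=L\,c(z)+L|D-D_0|^q+|T-T_0|+|T:D-T_0:D_0|.$$

**Corollary 2.2.** *For every $z_0\in\mathcal U$ and $\eta>0$ there is a test pair on $Y$ such that $z_0+w$ takes values in $\mathcal U$ and*

$$\int_Yg(z_0;z_0+w)\le30\,c(z_0)+\eta.$$

*Proof.* Let $h$ be the envelope of $g(z_0;\cdot)$ from Lemma A.2. It is continuous and $\mathcal C$-convex. It satisfies (2.6), because $h\le g(z_0;\cdot)$ and $c$ vanishes on $\mathcal G\cap\mathcal U$. By (2.3), $h(z_0^\flat)\le2c(z_0)$. Proposition 2.1 gives $h(z_0)\le29c(z_0)$, and the assertion follows from the definition of $h$. ∎

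It is essential that this bound does not depend on $L$.

## 3. Mathematical analysis of flows of piezoviscous fluids

Let $\Omega\subset\mathbb R^3$ be a bounded domain, $t_*\in(0,\infty)$ and $Q=(0,t_*)\times\Omega$. We normalize the density to one and study the system

$$\begin{aligned}
\operatorname{div}v=0,\qquad\partial_tv+\operatorname{div}(v\otimes v)&=\operatorname{div}T+b&&\text{in }Q,\\
T&=-pI+\mu(p)Dv&&\text{in }Q,\\
v&=0&&\text{on }(0,t_*)\times\partial\Omega,\\
\frac1{|\Omega|}\int_\Omega p\,dx&=p_0&&\text{in }(0,t_*),\\
v(0)&=v_0&&\text{in }\Omega.
\end{aligned}\tag{3.1}$$

The mean pressure $p_0$ is part of the data, since the value of the pressure affects the motion. For steady flows we put $Q=\Omega$ and omit the time variable, the time derivatives and the initial condition. With this convention, Sections 3.1 and 3.2 cover both cases.

The monotonicity arguments of [2] are not available for $\mathcal G$. We use convex integration, in the framework of Tartar [22] and Müller and Šverák [17]. Solutions of ill-posed diffusion equations were constructed by means of oscillations by Höllig [13] and Zhang [23]; see also [16] for parabolic systems. In the constructions for the Euler equations [6] and for power-law fluids [5], the oscillations act through the convective term. Here they act through the constitutive relation, and the convective term is of lower order.

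### 3.1. Function spaces and notions of solution

We denote by $L^2_{\rm div}$ the closure in $L^2(\Omega)^3$ of the smooth, compactly supported solenoidal fields, and by $W^{1,2}_{0,\rm div}$ the solenoidal subspace of $W_0^{1,2}(\Omega)^3$. Let $v_0\in L^2_{\rm div}$, $b\in L^1(0,t_*;L^2(\Omega)^3)$ and $p_0\in L^1(0,t_*)$.

**Definition 3.1.** A *flow* is a pair $(v,T)$ with

$$v\in C([0,t_*];L^2_{\rm div})\cap L^2(0,t_*;W^{1,2}_{0,\rm div}),\qquad T\in L^1(Q;\mathbb M),\qquad T:Dv\in L^1(Q),$$

which has the following properties. The balance of momentum holds in the sense of distributions in $Q$, $v(0)=v_0$, the mean of $p=-\frac13\operatorname{tr}T$ over $\Omega$ equals $p_0(t)$ for almost all $t$, and

$$\frac12\|v(t)\|_2^2+\int_0^t\!\!\int_\Omega T:Dv=\frac12\|v_0\|_2^2+\int_0^t\!\!\int_\Omega b\cdot v\qquad\text{for all }t\in[0,t_*]. \tag{3.2}$$

In the steady case, (3.2) reads $\int_\Omega T:Dv=\int_\Omega b\cdot v$.

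A *weak solution* of (3.1) is a flow with $(Dv,T)\in\mathcal G$ almost everywhere in $Q$.

A *strict subsolution* is a flow such that

1. $v$, $\nabla v$ and $T$ are continuous in $Q$;
2. $\operatorname{dev}T=0$ wherever $Dv=0$;
3. $T:Dv\ge\lambda_0|Dv|^2$ in $Q$ for some constant $\lambda_0>\mu_-$;
4. $\inf_Qp>p_-$, in case $p_->-\infty$.

Thus, for a weak solution, $p$, $\mu(p)Dv$ and $\mu(p)|Dv|^2$ are all integrable up to the boundary.

### 3.2. Approximation of subsolutions

**Theorem 3.2.** *Assume (2.1). Let $(\bar v,\bar T)$ be a strict subsolution, $q\in[2,\infty)$ and $\varepsilon>0$. Then there is a weak solution $(v,T)$ with the same data such that $p\ge p_-$ almost everywhere and*

$$\|v-\bar v\|_{L^\infty(Q)}+\|\nabla(v-\bar v)\|_{L^q(Q)}\le\varepsilon.$$

*Proof.* For a strict subsolution $(v,T)$ we write

$$z=(Dv,T),\qquad O=\{y\in Q;\ Dv(y)\ne0\},\qquad J(v,T)=\int_Oc(z).$$

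The set $O$ is open, $z$ maps $O$ into $\mathcal U$, and $J(v,T)<\infty$ by (2.4).

**Step 1. Modification of a subsolution.** Given a test pair $(\Phi,\sigma)$ on $O$, we put

$$v'=v+\varphi,\qquad T'=T+\sigma+\partial_t\Phi+v'\otimes v'-v\otimes v-\varpi(t)I, \tag{3.3}$$

where

$$\varpi(t)=\frac1{3|\Omega|}\int_\Omega\operatorname{tr}\big(\partial_t\Phi+v'\otimes v'-v\otimes v\big)\,dx.$$

We check that $(v',T')$ is a flow with the same data. The balance of momentum is preserved because $\operatorname{div}\sigma=0$ and $\operatorname{div}\partial_t\Phi=\partial_t\varphi$. The mean pressure is preserved because $\int_\Omega\operatorname{tr}\sigma=-\int_\Omega x\cdot\operatorname{div}\sigma=0$.

It remains to verify (3.2). The function $v'\otimes v':\nabla v'-v\otimes v:\nabla v$ is the divergence of the compactly supported field $\frac12(|v'|^2v'-|v|^2v)$. Hence

$$\int_\Omega(T'-T):Dv'=-\int_\Omega\partial_t\varphi\cdot v'-\int_\Omega v\otimes v:\nabla\varphi.$$

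We add $\int_\Omega T:D\varphi$, integrate in time, and use the balance of momentum for $(v,T)$ tested with $\varphi$. This gives

$$\int_0^t\!\!\int_\Omega(T':Dv'-T:Dv)=\int_0^t\!\!\int_\Omega b\cdot\varphi-\int_\Omega v(t)\cdot\varphi(t)-\frac12\|\varphi(t)\|_2^2,$$

which is exactly what (3.2) requires.

Let $N\subset O$ be a compact set containing the support of the test pair. Outside $N$ we have $Dv'=Dv$ and $T'=T-\varpi I$. Consequently, $(v',T')$ is a strict subsolution with the same set $O$, provided that $z'=(Dv',T')$ maps $N$ into $\mathcal U$ and $\|\varpi\|_\infty$ is small enough.

**Step 2. Reduction of the defect.** We claim that for every $\delta>0$ the test pair can be chosen so that $(v',T')$ is a strict subsolution with the same set $O$ and

$$\|v'-v\|_\infty+\|Dv'-Dv\|_q+J(v',T')\le\delta, \tag{3.4}$$

$$\|T'-T\|_1+\|T':Dv'-T:Dv\|_1\le30J(v,T)+\delta. \tag{3.5}$$

All norms are taken over $Q$. Write $J=J(v,T)$, and choose $\eta>0$ and $L\ge1$ with

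$$3\eta(|Q|+1)\le\delta,\qquad\frac{30J+\delta}L\le\min\Big\{\frac\delta3,\Big(\frac\delta3\Big)^q\Big\}.$$

For each $y\in O$, Corollary 2.2 with $z_0=z(y)$ provides a test pair on $Y$, with field $w^y$. The range of $z(y)+w^y$ is a compact subset of $\mathcal U$. By continuity there is $r(y)>0$ with the following property. If $|y'-y|\le r(y)$, $\xi\in w^y(Y)$ and $B\in\mathbb M$ with $|B|\le r(y)$, then $y'\in O$, $z(y')+\xi+(0,B)\in\mathcal U$, and

$$g\big(z(y');z(y')+\xi+(0,B)\big)\le g\big(z(y);z(y)+\xi\big)+\eta,\qquad30c(z(y))\le30c(z(y'))+\eta. \tag{3.6}$$

Vitali's covering theorem gives finitely many disjoint closed cubes $Y_i\subset O$, with centres $y_i$ and diameters at most $r(y_i)$, whose union $N$ satisfies

$$L\int_{O\setminus N}c(z)<\eta.$$

We transplant the test pair associated with $y_i$ to $Y_i$ by (2.9), and use the sum of these pairs in (3.3). The velocity $v$ is bounded on $N$. Hence, as $k\to\infty$, the functions $\varphi$, $\varpi$ and $T'-T-\sigma$ tend to zero uniformly.

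For large $k$, (3.6) therefore applies on each $Y_i$ with $B=T'-T-\sigma$. So $(v',T')$ is a strict subsolution, and

$$\int_Ng(z;z')\le30J+3\eta|Q|.$$

On $O\setminus N$ we have $g(z;z')=Lc(Dv,T-\varpi I)+\sqrt3|\varpi|$. By (2.4) and dominated convergence, the integral of this function is less than $2\eta$ for large $k$. On $Q\setminus O$ the only change is $T'-T=-\varpi I$, whose $L^1$ norm is less than $\eta$ for large $k$. Altogether,

$$L\,J(v',T')+L\|Dv'-Dv\|_q^q+\|T'-T\|_1+\|T':Dv'-T:Dv\|_1\le30J+\delta.$$

This gives (3.5). It also gives (3.4) once $k$ is so large that $\|\varphi\|_\infty\le\delta/3$.

**Step 3. Passage to the limit.** Starting from $(\bar v,\bar T)$, we apply Step 2 repeatedly with $\delta=2^{-j}\delta_0$, $j=1,2,\dots$. We obtain strict subsolutions $(v_j,T_j)$ with $J(v_j,T_j)\le2^{-j}\delta_0$. The right-hand sides of (3.4) and (3.5) are then summable in $j$.

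By Korn's inequality for compactly supported fields, $v_j-\bar v$ converges uniformly and in $L^q(0,t_*;W_0^{1,q})$. Its limit $v-\bar v$ satisfies the required estimate if $\delta_0$ is small. Moreover, $T_j\to T$ in $L^1(Q)$, and $T_j:Dv_j$ converges in $L^1(Q)$. Passing to a subsequence that converges almost everywhere, we identify the latter limit as $T:Dv$.

Every condition in the definition of a flow passes to the limit, and so does the inequality $p_j\ge p_-$.

**Step 4. Identification of the constitutive relation.** Put $z_j=(Dv_j,T_j)$. Along a subsequence, $z_j\to(Dv,T)$ almost everywhere in $Q$ and $c(z_j)\to0$ almost everywhere in $O$. By (2.3), the states $z_j^\flat\in\mathcal G$ have the same limit in $O$. Since $\mathcal G$ is closed, $(Dv,T)\in\mathcal G$ almost everywhere in $O$.

In $Q\setminus O$ we have $Dv_j=0$ and $\operatorname{dev}T_j=0$, so $z_j\in\mathcal G$ for every $j$. The limit lies in $\mathcal G$ there as well. ∎

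**Corollary 3.3.** *Assume (2.1).*

*(i) If there is a strict subsolution with $\bar v\not\equiv0$, then (3.1) has infinitely many weak solutions with distinct velocities and $p\ge p_-$.*

*(ii) Let a weak solution have $v\not\equiv0$, let $v$, $\nabla v$ and $p$ be continuous in $Q$, and let $p$ be bounded below. Then there are infinitely many other weak solutions with the same data.*

*(iii) Let $(\bar v,-\bar pI+\lambda D\bar v)$ be a Navier–Stokes flow with constant $\lambda>\inf\mu$, and let $\bar v$, $\nabla\bar v$ and $\bar p$ be continuous in $Q$. Then $\bar v$ is a uniform limit of velocities of weak solutions of (3.1) with the same data.*

*Proof.* (i) By Korn's inequality, $O\ne\emptyset$. Take a test pair $(\Phi,0)$ on $O$ with $\varphi\not\equiv0$. By Step 1 above, $\bar v+\alpha\varphi$ is the velocity of a strict subsolution for all small $|\alpha|$. Each of these velocities is a uniform limit of velocities of weak solutions, so the latter cannot be finite in number.

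(ii) Such a solution is a strict subsolution for any $p_-<\inf p$, with $\lambda_0=\mu(\inf p)$. Apply (i).

(iii) The flow is a strict subsolution for $p_-=-\infty$. Apply Theorem 3.2. ∎

### 3.3. Analysis of steady flows

**Theorem 3.4.** *Assume (2.1). Let $\Omega$ be a bounded smooth domain, $b\in L^6(\Omega)^3$ and $p_0\in\mathbb R$. Then the steady problem (3.1) has a weak solution. If $b$ is not a gradient, it has infinitely many. If $p_-\in\mathbb R$ is given and $p_0$ is large enough, these solutions can be chosen with $p\ge p_-$.*

*Proof.* Fix $p_-\in[-\infty,\infty)$ and $\lambda>\mu_-$. By Lemma A.3(i), the steady Navier–Stokes system with viscosity $\lambda/2$ has a solution $(\bar v,\tilde p)\in W^{2,6}\times W^{1,6}$ with $\int_\Omega\tilde p=0$. The functions $\nabla\bar v$ and $\tilde p$ are continuous and bounded. Put

$$\bar T=-(p_0+\tilde p)I+\lambda D\bar v.$$

Then $(\bar v,\bar T)$ is a strict subsolution whenever $p_0+\min\tilde p>p_-$. This condition always holds for $p_-=-\infty$. If $b$ is not a gradient, then $\bar v\not\equiv0$. Theorem 3.2 and Corollary 3.3(i) complete the proof. ∎

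### 3.4. Analysis of unsteady flows

**Theorem 3.5.** *Assume (2.1). Let $\Omega$ be a bounded smooth domain, $t_*\in(0,\infty)$, and*

$$v_0\in L^2_{\rm div},\qquad b\in C([0,t_*];L^6(\Omega)^3),\qquad p_0\in C([0,t_*]).$$

*Then (3.1) has a weak solution. If $v_0\ne0$, it has infinitely many.*

*Proof.* We take $p_-=-\infty$. By Theorem 3.2 and Corollary 3.3(i), it suffices to construct one strict subsolution. We use a Navier–Stokes flow whose viscosity depends on time and is large enough to keep the flow regular.

**Step 1. The velocity.** Let $\mathbb P$ be the Helmholtz projection and $A$ the Stokes operator. Extend $b$ by $b(t_*)$ for $t>t_*$. For $\varepsilon\in(0,1)$ put

$$\kappa(s)=\varepsilon\min\{s,1\}^4,\qquad t(s)=\int_0^s\kappa.$$

We look for $U=e^{-sA}v_0+u$ with

$$u(s)=\int_0^se^{-(s-s')A}\,\mathbb P F(s')\,ds',\qquad F(s)=\kappa(s)\big(b(t(s))-(U\cdot\nabla)U(s)\big). \tag{3.7}$$

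Let $u$ range over the unit ball of the space of bounded continuous maps $[0,\infty)\to C^1(\overline\Omega)^3$. By Lemma A.3(ii) and the embedding $W^{4,2}\subset C^1$,

$$\min\{s,1\}^2\,\|U(s)\|_{C^1}\le C,$$

where $C$ is independent of $\varepsilon$. Hence $\sup_s\|F(s)\|_6\le C\varepsilon$, and $F$ depends on $u$ with Lipschitz constant $C\varepsilon$.

By Lemma A.3(iii), the map defined by (3.7) is a contraction of the unit ball for small $\varepsilon$. We fix such an $\varepsilon$ with $2/\varepsilon>\inf\mu$.

The fixed point solves $\partial_sU+AU=\mathbb PF$, belongs to $C([0,\infty);L^2_{\rm div})$, and satisfies

$$\frac12\|U(s)\|_2^2+2\int_0^s\|DU\|_2^2=\frac12\|v_0\|_2^2+\int_0^s\kappa\int_\Omega b\cdot U. \tag{3.8}$$

**Step 2. The pressure.** Define functions $p_1(s)$ and $p_2(s)$ with zero mean by

$$\nabla p_1=(I-\mathbb P)F,\qquad\nabla p_2=(I-\mathbb P)\Delta U.$$

The second definition makes sense for almost all $s$, by Lemma A.3(ii). We then have

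$$\partial_sU-\Delta U+\nabla(p_1+p_2)=F.$$

The function $p_1$ is bounded and continuous for $s>0$, with values in $W^{1,6}\subset C(\overline\Omega)$.

The function $p_2$ is harmonic in $x$. To estimate it, solve $\Delta\chi=p_2$ with $\partial_n\chi=0$ on $\partial\Omega$. Then

$$\|p_2\|_2^2=-\int_\Omega\Delta U\cdot\nabla\chi=\int_\Omega\nabla U:\nabla^2\chi-\int_{\partial\Omega}\partial_nU\cdot\nabla\chi.$$

Since $\|\nabla\chi\|_{1,2}\le C\|p_2\|_2$, it follows that

$$\|p_2\|_2\le C\big(\|\nabla U\|_2+\|\nabla U\|_{L^2(\partial\Omega)}\big). \tag{3.9}$$

The map $U\mapsto p_2$ is linear, and $U$ is continuous in $C^1(\overline\Omega)$ for $s>0$. So $p_2$ has a representative that is continuous for $s>0$ with values in $L^2(\Omega)$. By the mean value property, $p_2$ is continuous in $(0,\infty)\times\Omega$.

Finally, we apply the trace inequality $\|\nabla V\|_{L^2(\partial\Omega)}^2\le C\|V\|_{1,2}\|V\|_{2,2}$ to $V=e^{-sA}v_0$. Together with Lemma A.3(ii) and (3.9), it gives

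$$\|p_2(s)\|_2\le C(1+s^{-3/4}).$$

**Step 3. The subsolution.** With $s=s(t)$ the inverse of $t(s)$, we set

$$\bar v(t)=U(s),\qquad\bar T(t)=-\Big(p_0(t)+\frac{p_1(s)+p_2(s)}{\kappa(s)}\Big)I+\frac2{\kappa(s)}DU(s).$$

Since $dt=\kappa\,ds$, this pair satisfies the balance of momentum, and (3.8) becomes (3.2). The same change of variables, together with (3.8) and Step 2, shows that $\bar T$ and $\bar T:D\bar v$ belong to $L^1(Q)$ and that $\bar v\in L^2(0,t_*;W^{1,2}_{0,\rm div})$. The mean pressure is $p_0$.

The functions $\bar v$, $\nabla\bar v$ and $\bar T$ are continuous in $Q$, and $\operatorname{dev}\bar T=(2/\kappa)D\bar v$ with $2/\kappa\ge2/\varepsilon>\mu_-$. Hence $(\bar v,\bar T)$ is a strict subsolution. If $v_0\ne0$, then $\bar v\not\equiv0$. ∎

## 4. Concluding remarks

We have shown that the equations for an incompressible fluid obeying the Barus law, or any other law satisfying (2.1), are solvable for large data. The mechanism is activation at high pressure. It does not rely on a degeneration of the viscosity at negative pressures: $\inf\mu$ may be positive, and Theorem 3.2 preserves any strict lower bound on the pressure.

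The same mechanism shows that the energy equality does not select a solution. Nor does regularity of the velocity in the classes $L^\infty(Q)\cap L^q(0,t_*;W^{1,q})$, $q<\infty$. An admissibility condition will presumably have to restrict the stress, which for our solutions is only known to be integrable.

Two questions are not settled here. Viscosities with at most linear growth are excluded, because Steps 2 and 3 of Proposition 2.1 need $p/\mu(p)\to0$. Planar flows are excluded as well, because in two dimensions $n\cdot Dn=0$ implies $P_nD=0$, so that Step 2 adds no stress.

## Appendix A. Auxiliary tools

The first lemma is elementary. Its second part is a variant of the rank-one decomposition of Sturm and Zhang [21].

**Lemma A.1.** *Let $D\in\mathbb M_0$.*

*(i) $D$ has a null frame, and every unit vector $e$ with $e\cdot De=0$ belongs to one.*

*(ii) If $R\in\mathbb M_0$ and $R:D=0$, then $R=\sum_{i=1}^3\operatorname{dev}(a_i\otimes a_i)$ with $a_i\cdot Da_i=0$ and $\sum_i|a_i|^2=3|R|$.*

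*Proof.* (i) A quadratic form with zero trace vanishes at some unit vector $e$. For any such $e$, the restriction of the form to $e^\perp$ again has zero trace, so it vanishes at a unit vector of $e^\perp$. The third diagonal entry is then zero too.

(ii) The matrix $B=|R|I+R$ is positive semidefinite, and $\operatorname{tr}(B^{1/2}DB^{1/2})=B:D=0$. Let $(f_i)$ be a null frame of $B^{1/2}DB^{1/2}$ and put $a_i=B^{1/2}f_i$. Then $a_i\cdot Da_i=0$ and $\sum_ia_i\otimes a_i=B$. Take the deviatoric part and the trace. ∎

The next lemma is a constrained version of a standard property of quasiconvex envelopes, compare Fonseca and Müller [7].

**Lemma A.2.** *Let $g:\mathcal U\to[0,\infty)$ be continuous, and define its envelope by*

$$h(z)=\inf\Big\{\int_Yg(z+w);\ w\text{ is generated by a test pair on }Y,\ \ (z+w)(Y)\subset\mathcal U\Big\}.$$

*Then $0\le h\le g$, and $h$ is $\mathcal C$-convex and continuous.*

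*Proof.* The choice $w=0$ gives $h\le g$.

Let $z=\theta z_1+(1-\theta)z_2$, where $z_1,z_2\in\mathcal U$, $\theta\in(0,1)$ and $z_1-z_2=(n\odot a,\tau)\in\mathcal C$. Fix a compact neighbourhood $\mathcal K\subset\mathcal U$ of the segment $[z_1,z_2]$, and let $\eta>0$ be small.

Choose a smooth 1-periodic function $\gamma$ with zero mean and values in $[-\theta,1-\theta]$. We require it to equal $1-\theta$ on an interval of length $\theta-\eta$, and $-\theta$ on an interval of length $1-\theta-\eta$. Let $\gamma_j$ be its $j$th periodic primitive with zero mean. Choose $\zeta\in C_c^\infty(Y;[0,1])$ equal to one on an open set of measure at least $1-\eta$.

Let $\Lambda$ be the matrix of $x\mapsto n\times x$, and put

$$\psi=k^{-4}\zeta\,\gamma_4(kn\cdot x)\,a\times n,\qquad B=k^{-2}\zeta\,\gamma_2(kn\cdot x)\,\Lambda^\top\tau\Lambda,$$

$$\Phi=2D\operatorname{curl}\psi,\qquad\sigma_{ij}=\epsilon_{i\alpha\beta}\,\epsilon_{j\alpha'\beta'}\,\partial_\alpha\partial_{\alpha'}B_{\beta\beta'}.$$

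This is a test pair, with $\varphi=\Delta\operatorname{curl}\psi$. Since $n\times(a\times n)=a$ and $\Lambda\Lambda^\top=I-n\otimes n$,

$$w=\zeta\,\gamma(kn\cdot x)(z_1-z_2)+O(k^{-1}),$$

and the remainder vanishes on the open set where $\zeta=1$.

For large $k$, the field $z+w$ therefore takes values in $\mathcal K$. It equals $z_1$ and $z_2$ on open sets of measure at least $\theta-3\eta$ and $1-\theta-3\eta$, respectively. We fill these sets, up to measure $\eta$, with finitely many disjoint cubes. Into these cubes we transplant, by (2.9), test pairs that attain $h(z_1)$ and $h(z_2)$ up to $\eta$. This yields

$$h(z)\le\theta h(z_1)+(1-\theta)h(z_2)+C\eta\,(1+\max_{\mathcal K}g).$$

Letting $\eta\to0$ shows that $h$ is $\mathcal C$-convex.

The cone $\mathcal C$ spans $\mathbb M_0\times\mathbb M$. In coordinates given by a basis chosen from $\mathcal C$, the function $h$ is locally bounded and separately convex. Hence it is locally Lipschitz. ∎

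Finally, we record the classical facts used in Sections 3.3 and 3.4. See [9] for (i), [19] for (ii), and [12] for (iii).

**Lemma A.3.** *Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain.*

*(i) For every positive viscosity and every $b\in L^6$, the steady Navier–Stokes system with the no-slip condition has a solution in $W^{2,6}\times W^{1,6}$.*

*(ii) For $v_0\in L^2_{\rm div}$, $s>0$ and $k\in\{1,2,4\}$, we have $\|e^{-sA}v_0\|_{k,2}\le Cs^{-k/2}\|v_0\|_2$. If $F\in L^2_{\rm loc}([0,\infty);L^2)$, then the solution of $\partial_su+Au=\mathbb PF$, $u(0)=0$, satisfies $\partial_su,\nabla^2u\in L^2_{\rm loc}([0,\infty);L^2)$.*

*(iii) The projection $\mathbb P$ is bounded on $L^6$. On the solenoidal subspace of $L^6$, the semigroup $e^{-sA}$ is analytic and exponentially decaying, and the domain of $A$ embeds into $W^{2,6}$. By the Gagliardo–Nirenberg inequality, there is therefore $\delta>0$ such that*

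$$\|e^{-sA}\mathbb PF\|_{C^1(\overline\Omega)}\le Cs^{-3/4}e^{-\delta s}\|F\|_6.$$
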